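\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\setenumerate{label=(\alph*)}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\tw}{\mathbin{\widetilde{\times}}}
\DeclareMathOperator{\exc}{exc}

\begin{document}

\title{Spanning manifolds with as many handles as possible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a higher-dimensional analogue of the Ringel--Youngs theorem, in Dirac-type form. For each $d\ge 3$ there is an $\e>0$ such that, for all large $n$, a $(d+1)$-uniform hypergraph on $n$ vertices with minimum codegree at least $(1-\e)n$ contains a spanning triangulation of the $d$-sphere with $g$ handles precisely when $\binom{d+2}{2}g\le\binom{n-d-1}{2}$. This determines, for all large $g$, the least number of vertices needed to triangulate this manifold, and it shows that there are infinitely many tight triangulations in every dimension. The sphere may be replaced by any connected closed PL manifold, at the cost of an additive constant in the inequality.
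\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the manifolds that can be found as spanning subcomplexes of a dense hypergraph. A \emph{copy} of a closed PL $d$-manifold in a $(d+1)$-uniform hypergraph (or \emph{$(d+1)$-graph}) is a set of edges that generates a combinatorial triangulation of the manifold. The copy is \emph{spanning} if it uses every vertex. Answering a question of Gowers and Conlon, Georgakopoulos, Haslegrave, Montgomery and Narayanan~\cite{GHMN} showed that minimum codegree $n/3+o(n)$ forces a spanning copy of any given surface in an $n$-vertex $3$-graph, and they asked what happens for manifolds of higher dimension; see~\cite{ALLR,DHLNZ,ILMPS} for subsequent work.

In these results the manifold stays fixed as $n$ grows. Here we allow it as many handles as $n$ vertices can support. The difficulty then begins with the complete hypergraph, where the question is how many vertices it takes to triangulate a manifold.

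For surfaces, the answer is classical. Euler's formula shows that an orientable surface of genus $g$ needs at least $(7+\sqrt{1+48g})/2$ vertices. That Heawood's number is essentially the truth, for orientable and non-orientable surfaces alike, is the content of the map colour theorem of Ringel and Youngs~\cite{RY} and its companions~\cite{JR,Ringel}.

In higher dimensions only the lower bound has been available. For a connected closed PL $d$-manifold $\NN$, write $\NN_g$ for the connected sum of $\NN$ with $g$ copies of $\Sp^{d-1}\times\Sp^1$. The analogues of the surfaces are the connected sum of $g$ copies of $\Sp^{d-1}\times\Sp^1$, and the connected sum of $g$ copies of the non-orientable bundle $\Sp^{d-1}\tw\Sp^1$. We call these the orientable and the non-orientable \emph{$d$-sphere with $g$ handles}. A theorem of Novik and Swartz~\cite{NS}, conjectured by Kalai~\cite{Kalai}, implies that for $d\ge3$ an $n$-vertex triangulation of either manifold satisfies
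\begin{equation}\label{heawood}
\binom{d+2}{2}g\le\binom{n-d-1}{2};
\end{equation}
see~\cite{LSS}. This inequality, which had been conjectured by K\"uhnel, is the exact counterpart of Heawood's.

\begin{problem}\label{q:sharp}
For $d\ge 3$, does the $d$-sphere with $g$ handles have an $n$-vertex triangulation whenever~\eqref{heawood} holds?
\end{problem}

The cases of equality are of particular interest. A connected simplicial complex $M$ is \emph{tight} over a field $\F$ if the inclusion of every induced subcomplex is injective on homology with coefficients in $\F$. Tightness is a combinatorial form of convexity, studied at length by K\"uhnel~\cite{Kuhnel95} and by K\"uhnel and Lutz~\cite{KL}. The Ringel--Youngs theorem supplies infinitely many tight surfaces, but examples in higher dimensions are rare, and the following basic question is recorded as open in~\cite{BDSS}.

\begin{problem}\label{q:tight}
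Is there a dimension $d\ge3$ with infinitely many tight triangulations of closed $d$-manifolds?
\end{problem}

Finally, there is the question in the spirit of Dirac's theorem from which we started.

\begin{problem}\label{q:dirac}
Does large minimum codegree force a spanning copy of every sphere with handles that the complete hypergraph contains?
\end{problem}

We answer Problem~\ref{q:tight} in every dimension, and Problems~\ref{q:sharp} and~\ref{q:dirac} for all large $n$. The minimum codegree $\delta_d(\HH)$ of a $(d+1)$-graph $\HH$ is the least number of edges containing a set of $d$ vertices. Our main result is the following.

\begin{theorem}\label{main}
For every connected closed PL manifold $\NN$ of dimension $d\ge3$, there are an integer $\kappa\ge0$ and an $\e>0$ such that the following holds for all sufficiently large $n$ and all $g\ge 0$. A $(d+1)$-graph $\HH$ on $n$ vertices with $\delta_d(\HH)\ge(1-\e)n$ contains a spanning copy of $\NN_g$ if and only if
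\[\binom{d+2}{2}g+\kappa\le\binom{n-d-1}{2}.\]
Moreover, $\kappa=0$ when $\NN=\Sp^d$, and $\kappa=\binom{d+2}{2}$ when $\NN=\Sp^{d-1}\tw\Sp^1$.
\end{theorem}

Taking $\HH$ to be complete gives Heawood's formula in all dimensions.

\begin{corollary}\label{formula}
Let $d\ge3$. For all sufficiently large $g$, the least number of vertices in a triangulation of the $d$-sphere with $g$ handles, orientable or not, is
\[\left\lceil\frac{2d+3+\sqrt{1+4(d+1)(d+2)g}}{2}\right\rceil.\]
\end{corollary}

Some restriction on $g$ is needed: for $g=1$ the formula gives $2d+3$, while one of the two sphere bundles requires $2d+4$ vertices~\cite{BD08,CSS}.

\begin{corollary}\label{tight}
Let $d\ge3$. For every sufficiently large $n$ such that $(d+1)(d+2)$ divides $(n-d-1)(n-d-2)$, there is an $n$-vertex triangulation of a closed orientable $d$-manifold that is tight over every field. There is also a non-orientable one that is tight over $\F_2$.
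\end{corollary}

Bagchi, Datta and Spreer~\cite{BDS} showed that every tight triangulation of a closed $3$-manifold is a sphere with handles attaining equality in~\eqref{heawood}. Hence, for large $n$, a tight triangulation of a closed $3$-manifold on $n$ vertices exists if and only if $n\equiv0,4,5$ or $9\pmod{20}$.

These statements follow from a theorem which lets us prescribe the whole $1$-skeleton. Write $v(N)$ and $e(N)$ for the numbers of vertices and edges of a complex or graph $N$.

\begin{theorem}\label{skeleton}
For every connected closed combinatorial manifold $N$ of dimension $d\ge 3$, there is an $\e>0$ such that the following holds for all sufficiently large $n$. Let $\HH$ be a $(d+1)$-graph and $G$ a graph on the same $n$ vertices, with $\delta_d(\HH),\delta(G)\ge(1-\e)n$ and
\[e(G)-(d+1)n=e(N)-(d+1)v(N)+\binom{d+2}{2}g\]
for some integer $g$. Then $\HH$ contains a spanning copy of $N_g$ whose $1$-skeleton is $G$. If all vertex links of $N$ are stacked spheres, then the same is true of this copy.
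\end{theorem}

Let us compare these results with earlier ones. Equality in~\eqref{heawood} was attained by K\"uhnel~\cite{Kuhnel86} for $g=1$, by Bagchi and Datta~\cite{BD11} for $d=4$ and $g=3$, and by Datta and Singh~\cite{DS} for $n=d^2+5d+5$. Burton, Datta, Singh and Spreer~\cite{BDSS} found further examples in low dimensions by computer, and Lutz, Sulanke and Swartz~\cite{LSS} treated small $g$ in dimension three. To our knowledge, in each fixed dimension $d\ge3$, Problem~\ref{q:sharp} had been settled for only finitely many $g$.

Our approach comes from design theory instead. Approximate decompositions were used to embed random graphs in surfaces by R\"odl and Thomas~\cite{RT}. To reach an exact result we use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}, with absorbers modelled on those of Barber, K\"uhn, Lo and Osthus~\cite{BKLO} and on the omni-absorbers and boosters of Delcourt and Postle~\cite{DP}.

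Section~\ref{s:prelim} fixes notation and states the results we quote. Section~\ref{s:outline} sketches the argument, which is carried out in Section~\ref{s:proof}. Section~\ref{s:conc} lists what remains open.

\section{Preliminaries}\label{s:prelim}
Throughout, $d\ge3$ is fixed, and we put
\[r=d+1\qquad\text{and}\qquad h=\binom{r+1}{2}.\]
From now on, a \emph{manifold} is a finite $d$-dimensional simplicial complex in which every vertex link is a PL sphere; it need not be connected. Its facets have $r$ vertices. We identify a graph with its edge set when convenient, and write $\delta$ and $\Delta$ for minimum and maximum degree.

The \emph{excess} of a manifold $M$ with $c(M)$ components is
\[\exc(M)=e(M)-r\,v(M)+h\,c(M).\]
If $M$ is connected and has $n$ vertices, then
\begin{equation}\label{upper}
\exc(M)\le\binom n2-rn+h=\binom{n-r}{2}.
\end{equation}
Together with the following theorem of Novik and Swartz~\cite{NS}, this gives~\eqref{heawood}.

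\begin{theorem}\label{lbt}
Every triangulation $M$, combinatorial or not, of a connected closed $d$-manifold satisfies $\exc(M)\ge h\,\beta_1(M;\F_2)$. \qed
\end{theorem}

We build manifolds with three operations going back to Walkup~\cite{Walkup}.
\begin{enumerate}[label=(O\arabic*)]
\item Add a disjoint copy of the boundary of a $(d+1)$-simplex.
\item \emph{Subdivide} a facet, replacing it by the cone over its boundary from a new vertex.
\item \emph{Glue} two facets $P$ and $Q$ along a bijection $\varphi\colon P\to Q$ such that $x$ and $\varphi(x)$ are at distance at least $3$ for all $x\in P$. That is, delete $P$ and $Q$ and identify each $x$ with $\varphi(x)$.
\end{enumerate}
Each of these produces a manifold. In an oriented manifold, a gluing \emph{respects the orientation} if $\varphi$ reverses the orientations of the two facets, so that the result inherits an orientation.

Let $N$ be a connected manifold, oriented if it is orientable. We say that $M$ is \emph{derived from $N$} if it is obtained from $N$ by these operations, with all gluings respecting the orientation when $N$ is orientable. An oriented manifold obtained in this way from the empty complex is \emph{standard}. Adding a disjoint standard manifold, with either orientation, is thus a permitted sequence of operations. Recall that a \emph{stacked sphere} is one obtained from the boundary of a simplex by repeatedly subdividing facets.

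\begin{proposition}\label{walkup}
If $M$ is derived from $N$, then $\exc(M)=\exc(N)+hg$ for some integer $g\ge0$. If $M$ is connected, then it is PL homeomorphic to $N_g$. If all vertex links of $N$ are stacked spheres, then so are those of $M$.
\end{proposition}
\begin{proof}
The first two operations preserve the excess. A gluing removes $r$ vertices and $\binom r2$ edges, and $r^2-\binom r2=h$. So a gluing between two components, which forms their connected sum, preserves the excess, while a gluing within a component increases it by $h$. The latter adds a summand $\Sp^{d-1}\times\Sp^1$ or $\Sp^{d-1}\tw\Sp^1$. Only the first kind occurs when orientations are respected, and in the presence of a non-orientable summand the two kinds give homeomorphic results. Finally, the operations change links only by subdividing facets and forming connected sums, and both preserve the class of stacked spheres.
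\end{proof}

The next criterion is due to Effenberger~\cite{Eff} and to Bagchi and Datta~\cite{BD14}.

\begin{theorem}\label{criterion}
Let $M$ be an $n$-vertex manifold, orientable over a field $\F$, whose $1$-skeleton is complete and whose vertex links are stacked spheres. If $d\ge4$, or if $d=3$ and $\beta_1(M;\F)=(n-4)(n-5)/20$, then $M$ is tight over $\F$. \qed
\end{theorem}

We need two results on graph decompositions. The first is Wilson's theorem~\cite{Wilson}.

\begin{theorem}\label{wilson}
For each $m\ge2$ and all sufficiently large $n\equiv1\pmod{m(m-1)}$, the graph $K_n$ decomposes into copies of $K_m$. \qed
\end{theorem}

The second combines the work of Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO} with that of Montgomery~\cite{Mont}. What matters to us is that the degree condition depends only on the chromatic number of $F$.

\begin{theorem}\label{decomp}
Let $F$ be a graph of chromatic number $\chi\ge4$ whose degrees have greatest common divisor $1$, and let $\eta>0$. For all sufficiently large $m$, every $m$-vertex graph $G$ with $\delta(G)\ge(1-1/(100\chi)+\eta)m$ and $e(F)\mid e(G)$ decomposes into copies of $F$. \qed
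\end{theorem}

We use the usual exponential tail bounds for binomial and hypergeometric variables, together with the following consequence of Azuma's inequality; see~\cite{McD}.

\begin{proposition}\label{azuma}
Let $f$ be a function of a uniformly random permutation of $n$ elements which changes by at most $c$ under any transposition. Then $\mathbb P(|f-\mathbb Ef|\ge t)\le2\exp(-t^2/2c^2n)$. \qed
\end{proposition}

We write $a\ll b$ to mean that $a$ is sufficiently small in terms of $b$. Constants in a hierarchy are chosen from right to left, and may always depend on $d$ and on the manifold $N$ in Theorem~\ref{skeleton}.

\section{Overview of our strategy}\label{s:outline}
Suppose that $\HH$ and $G$ are complete. Given two disjoint facets of a manifold, we may join them by a handle without using new vertices. This consumes $h$ new edges, which form a fixed bipartite graph $J$. So we would like to start from a spanning sphere and decompose the remaining edges into copies of $J$. The obstacle is that both sides of each copy must already be facets, and only $O(n^2)$ of the $\binom nr$ possible sets ever are. General decomposition theorems cannot see so sparse a constraint.

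We therefore relax the problem. We allow several vertices of the manifold to represent the same vertex of $G$, but insist that each edge of $G$ is represented at most once. Now any family of edge-disjoint small manifolds is a legitimate starting point, and it remains to merge the copies of each vertex. Two copies can be merged by a \emph{tube}, which costs a bounded number of new edges. If the small manifolds have large minimum degree, then there are few copies compared with the number of edges, and a sparse reservoir of edges can pay for all the tubes.

There is one complication. We have no control over the facets between which a tube is needed, so the required edges may be unavailable. We instead pass through a small manifold placed at random. This creates further copies of vertices, but because they are placed at random, these can be merged at once by direct tubes. So the process terminates.

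At this point every edge outside the reservoir has been used, along with an unpredictable part of the reservoir. To finish, we prepare in advance a family of copies of $J$ that can decompose whatever is left. There are few enough of these that we can afford to make all their sides into facets at the outset. We arrange that no two of them share a side, so that every handle can be given the correct orientation.

\section{Proof of the main result}\label{s:proof}
Most of this section is devoted to Theorem~\ref{skeleton}; the other results are deduced in Section~\ref{s:deduce}. Throughout, $\HH$ is an $r$-graph and $G$ a graph on a set $V$ of $n$ vertices, and $\delta_d(\HH)\ge(1-\e)n$.

\subsection{Handles and tubes}
A \emph{labelled manifold} is a manifold $M$ with a map $\lambda\colon V(M)\to V$ that sends each facet bijectively to an edge of $\HH$, and sends distinct edges of $M$ to distinct edges of $G$. We refer to the elements of $V$ as \emph{labels}, and write $\Gamma(M)\subset G$ for the image of the $1$-skeleton of $M$. Our goal is a labelled manifold derived from $N$ for which $\lambda$ is bijective and $\Gamma(M)=G$.

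\begin{lemma}\label{join}
Let $P$ and $Q$ be disjoint facets of a labelled manifold $M$ with at most one label in common. Let $p_1,\dots,p_m$ and $q_1,\dots,q_m$ enumerate the vertices of $P$ and $Q$ that do not carry a common label, so that $m\in\{r-1,r\}$. Call $\lambda(p_i)\lambda(q_j)$ a \emph{cross pair} if $j\le i$. Suppose that every cross pair lies in $G\setminus\Gamma(M)$, and that every $r$-subset of $\lambda(P)\cup\lambda(Q)$ containing a cross pair is an edge of $\HH$. Then $m$ subdivisions and one gluing turn $M$ into a labelled manifold $M'$ such that
\begin{enumerate}
\item $\Gamma(M')$ consists of $\Gamma(M)$ and the cross pairs;
\item $M'$ has the same vertices as $M$, except that when $m=r-1$, the two vertices of $P\cup Q$ with the common label are identified;
\item\label{newfacets} all facets other than $P$ and $Q$ survive, and for each $j$ there are $r-1$ new facets containing $p_j$ and $q_j$ but no $q_l$ with $l>j$; and
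\item\label{swap} if $m=r$, then $P-p_r+q_1$ and $Q-q_1+p_r$ are facets of $M'$.
\end{enumerate}
If $M$ is oriented, then transposing two terms of one enumeration changes whether the gluing respects the orientation.
\end{lemma}
\begin{proof}
Let $P_0=P$. For $j=1,\dots,m$, subdivide $P_{j-1}$ with a new vertex $q_j'$ labelled $\lambda(q_j)$, and let $P_j=P_{j-1}-p_j+q_j'$. Step $j$ leaves behind $r-1$ facets other than $P_j$, each containing $p_j$ and $q'_j$. The facet $P_m$ is disjoint from $Q$ and has the same labels.

Adjacent vertices still have distinct labels. Each new edge either represents a cross pair or lies in $P_m$. So two edges have the same labels only if they are corresponding edges of $P_m$ and $Q$, and such edges are disjoint. It follows that corresponding vertices of $P_m$ and $Q$ are neither adjacent nor have a common neighbour. We may therefore glue $P_m$ to $Q$ according to the labels, and the listed properties are immediate. The last assertion holds because the orientation of $P_m$ is obtained from that of $P$ by writing $q_j'$ in place of $p_j$ for each $j$.
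\end{proof}

We call this operation adding a \emph{handle} when $m=r$, and a \emph{tube} when $m=r-1$. The cross pairs of a handle form the bipartite graph $J$ with \emph{sides} $\{p_1,\dots,p_r\}$ and $\{q_1,\dots,q_r\}$ and edges $p_iq_j$ for $j\le i$. This graph has $h$ edges and no isolated vertices, and $p_1$ is a leaf attached to $q_1$. We may also add handles to an unlabelled manifold, by labelling each vertex by itself and taking $\HH$ and $G$ to be complete.

\subsection{Manifolds of large minimum degree}
The following manifolds will cover the bulk of $G$.

\begin{lemma}\label{dense}
For every $K\ge1$, there is a standard manifold $F$ whose $1$-skeleton is $2r$-colourable, has minimum degree at least $K$, and has two vertices whose degrees differ by one. Moreover, $F$ has distinct facets $P_x\ni x$, one for each vertex $x$, such that no vertex lies in more than $2r$ of them.
\end{lemma}
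\begin{proof}
Subdividing the boundary of a simplex $r-1$ times, as in the previous proof, gives a sphere on $2r$ vertices with two disjoint facets $P$ and $Q$. Give its vertices distinct colours. Take a disjoint copy of this sphere for each $z\in\{0,1\}^K$, with facets $P^z$ and $Q^z$.

We add handles in $K$ rounds. At the start of round $t$, the following will hold.
\begin{enumerate}
\item The facets $P^z$ and $Q^z$ partition the vertex set.
\item All the $P^z$ have the same set of colours, and all the $Q^z$ have the complementary set.
\item If two of these facets lie in one component, then their indices agree in coordinates $t,\dots,K$.
\end{enumerate}
In round $t$, fix a colour $a$ appearing on the $P^z$ and a colour $b$ appearing on the $Q^z$. For each $z$, let $z'$ be obtained by changing the $t$th coordinate of $z$, and join $P^z$ to $Q^{z'}$ by a handle. Choose the enumerations so that $p_r$ has colour $a$ and $q_1$ has colour $b$, transposing $p_1$ and $p_2$ if this is needed to respect the orientation. The handles are vertex-disjoint and join facets that were in different components, so their cross pairs are new, and the colouring remains proper. Replacing $P^z$ and $Q^{z'}$ by the two facets in Lemma~\ref{join}\ref{swap} restores the three properties.

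Every vertex gains an edge in every round, so the final minimum degree is at least $K$. In each handle of the last round, assign to $p_j$ and $q_j$ two of the facets given for $j$ by Lemma~\ref{join}\ref{newfacets}. This gives the facets $P_x$.

Finally, repeat the construction, but permute $q_2,q_3,q_4$ cyclically in one handle of the last round. This still respects the orientation, and changes some degree by exactly one. Let $F$ be the disjoint union of the two versions.
\end{proof}

Fix the manifold $S$ given by Lemma~\ref{dense} with $K=3r^2$, and fix one of its facets, which we call the \emph{base}. Every vertex of $S$ lies in at least $2r$ facets other than the base. By Hall's theorem, we may assign to each vertex two \emph{private} facets containing it, all distinct and different from the base. We call a copy of $S$, with either orientation, a \emph{unit}.

\subsection{Absorbers}
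Next, we show how to use up an arbitrary set of $h$ edges with handles that do not interfere with each other.

\begin{lemma}\label{absorber}
For every graph $T$ with $h$ edges and no isolated vertices, there is a graph $A$ of order bounded in terms of $d$, in which $V(T)$ is an independent set, and there are decompositions $\FF_0$ of $A$ and $\FF_1$ of $A\cup T$ into copies of $J$, such that
\begin{enumerate}
\item\label{a1} each member of $\FF_0\cup\FF_1$ has at most two vertices in $V(T)$; and
\item\label{a2} two vertices on the same side of a member of $\FF_0\cup\FF_1$ are not both in $V(T)$, are not adjacent in $A\cup T$, and lie together in no other member.
\end{enumerate}
\end{lemma}
\begin{proof}
We first find the decompositions without requiring~\ref{a1} and~\ref{a2}. A \emph{hub} at a vertex $w$ is a copy of $J-p_1$ in which $w$ plays the role of $q_1$ and all other vertices are new. A hub at $w$ and any further edge at $w$ together form a copy of $J$.

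Let $t_1,\dots,t_h$ be the edges of $T$, and take a copy $J^*$ of $J$ on new vertices, with edges $y_1,\dots,y_h$. For each $i$, join an endpoint $v_i$ of $t_i$ to an endpoint $v_i'$ of $y_i$ by a path $v_iw_iv_i'$ through a new vertex, and attach hubs at $v_i$, $w_i$ and $v_i'$. Let $A_0$ be the union of $J^*$, the paths and the hubs. Giving the three hubs the edges $v_iw_i$, $w_iv_i'$ and $y_i$ respectively yields a decomposition $\mathcal D_0$ of $A_0$. Giving them $t_i$, $v_iw_i$ and $w_iv_i'$, and using $J^*$, yields a decomposition $\mathcal D_1$ of $A_0\cup T$.

For $v\in V(J)$, let $L_v$ be the subspace of $\F_2^{E(J)}$ spanned by the edges at $v$. For $z\in\F_2^{E(J)}$, let $J_z$ be the copy of $J$ in which $v$ is represented by the pair $(v,z+L_v)$, and let $B$ be the union of these copies. If $uv$ is an edge of $J$, then $L_u\cap L_v$ is spanned by that edge. So every edge of $B$ lies in exactly one $J_z$ with $z$ of even weight and exactly one with $z$ of odd weight. If $u$ and $v$ are distinct and not adjacent, then $L_u\cap L_v=0$, so two vertices on the same side of $J_z$ determine $z$. In particular, if $z\ne0$, then $J_z$ shares at most one vertex with $J_0$ on each side.

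For each $J'\in\mathcal D_0\cup\mathcal D_1$, take a copy of $B$ in which $J_0$ is identified with $J'$ and all other vertices are new. Let $A$ consist of $A_0$ and all edges of these copies that have a new endpoint. To form $\FF_i$, take the $J_z$ with $z$ of odd weight whenever $J'\in\mathcal D_i$, and the $J_z$ with $z\ne0$ of even weight whenever $J'\notin\mathcal D_i$. These are decompositions of the required graphs.

Since $J_0$ is never used, each side of a member contains at most one vertex that is not private to its copy of $B$. This gives~\ref{a1}. It also shows that a pair as in~\ref{a2} contains a private vertex, so it suffices to check~\ref{a2} within $B$, which we have done.
\end{proof}

The \emph{absorber for $T$} consists of $A$ and, for each side of each member of $\FF_0\cup\FF_1$, a unit whose base is that side and whose other vertices are new. By~\ref{a2}, these units are edge-disjoint from each other and from $A\cup T$, and none of their edges has both ends in $V(T)$. We orient the units independently, in such a way that for each member of $\FF_0\cup\FF_1$, the corresponding handle between the two bases respects the orientation.

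\subsection{Reservoirs and merging}
Fix $s>10r$ so large that $N$ and $S$ have fewer than $s$ vertices, and so that in any absorber, the orders of $A$ and of the units sum to at most $s$. Put $\theta=s^{-3r}$.

Let $R\subset G$ be a graph, and let $V$ be partitioned into $k$ \emph{classes} whose sizes differ by at most one. A label \emph{sees} a class $U$ if it is non-adjacent in $R$ to at most $\theta|U|$ elements of $U$. We call $R$ a \emph{reservoir with $k$ classes} if every label sees its own class, and any $2r$ labels see a common class. For $k=1$, this just says that $\delta(R)\ge(1-\theta)n$.

\begin{lemma}\label{choice}
Let $U$ be a class of a reservoir $R$ with $\e n\le\theta|U|$, and let $R'\subset R$ satisfy $\Delta(R\setminus R')\le\theta|U|$. Let $Z$ be a set of at most $s$ labels that see $U$. For each $u\in U$, let $Y_u\subset U$ be a set of at most $r$ labels containing $u$, and suppose that no label lies in more than $\theta|U|$ of these sets. Then there are $u_1,\dots,u_s\in U$, avoiding any given set of at most $\theta|U|$ labels, such that $Z,Y_{u_1},\dots,Y_{u_s}$ are pairwise disjoint and the following holds for each $i$. Writing
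\[Z_i=Z\cup\bigcup_{j\ne i}Y_{u_j},\]
the label $u_i$ is adjacent in $R'$ to all of $Z_i$, and forms an edge of $\HH$ with every $(r-1)$-subset of $Z_i$.
\end{lemma}
\begin{proof}
Choose the $u_i$ independently and uniformly from $U$. Fix $i$ and condition on the other choices. Then $Z_i$ is a fixed set of at most $s^2$ labels, all of which see $U$. At most $\theta|U|$ values of $u_i$ are forbidden, at most $s^2\theta|U|$ make $Y_{u_i}$ meet $Z_i$, at most $2s^2\theta|U|$ miss an edge of $R'$ to $Z_i$, and at most $s^{2r}\e n$ miss an edge of $\HH$. So $u_i$ fails with probability at most $2s^{2r}\theta<1/s$, and a union bound completes the proof.
\end{proof}

A \emph{pattern} is a set of at most $s$ vertices. Some of these, its \emph{roots}, are elements of $V$, and the others are \emph{free}. To \emph{place} a family of patterns in a reservoir $R$ is to map each pattern injectively into $V$, fixing its roots, so that the following hold. Every $r$-set containing a free vertex is sent to an edge of $\HH$. Every pair containing a free vertex is sent to an edge of $R$, and no edge of $R$ arises twice in this way.

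\begin{lemma}\label{place}
Let $1/n\ll\e\ll\beta\ll\beta',1/k$, and let $R$ be a reservoir with $k$ classes. Consider at most $\beta n^2$ patterns, with no label a root of more than $\beta n$ of them, and for each pattern fix a class seen by all its roots. Then the patterns can be placed in $R$, with free vertices in the chosen classes, so that each label lies in at most $\beta'n/s$ of their images.
\end{lemma}
\begin{proof}
Place the patterns one at a time, never again using a label once it has been the image of $\sqrt\beta n$ free vertices. At most $s\sqrt\beta n$ labels are excluded in this way. Each label lies in at most $3\sqrt\beta n$ images, so the edges taken from $R$ form a graph of maximum degree at most $3s\sqrt\beta n$. Both $s\sqrt\beta n$ and $3s\sqrt\beta n$ are less than $\theta|U|$ for every class $U$. Hence Lemma~\ref{choice}, with $Y_u=\{u\}$, applies at every step.
\end{proof}

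We now come to the merging of vertices. Given a partition of $V$ into classes, a \emph{marking} of a labelled manifold $M$ consists of the following facets, all distinct:
\begin{enumerate}
\item for each vertex $x$ of $M$, a facet $P_x$ containing $x$; and
\item for each label $v$, a \emph{home facet} $Q_v$ that has $v$ among its labels and has all its labels in the class of $v$.
\end{enumerate}

\begin{lemma}\label{merge}
Let $1/n\ll\e\ll\beta\ll\beta',1/k$. Let $M$ be a labelled manifold derived from $N$, and let $R$ be a reservoir with $k$ classes, edge-disjoint from $\Gamma(M)$. Suppose that $M$ has a marking in which each label appears on at most $\beta n$ marked facets. Then there is a bijectively labelled manifold $M'$ derived from $N$ with
\[\Gamma(M)\subset\Gamma(M')\subset\Gamma(M)\cup R\qquad\text{and}\qquad\Delta(\Gamma(M')\setminus\Gamma(M))\le\beta'n,\]
in which every unmarked facet of $M$ survives, with the same labels and orientation.
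\end{lemma}
\begin{proof}
Every label occurs, because it has a home facet. It occurs at most $\beta n$ times, because each vertex $x$ lies in its own marked facet $P_x$. We describe a step that reduces the number of occurrences of one label by one, leaves the other numbers unchanged, and maintains a marking.

Let $x$ and $y$ be distinct vertices with the same label $v$. The facets $P_x$ and $P_y$ share no other label, since distinct edges have distinct pairs of labels. Let $U$ be a class seen by all of $Z=\lambda(P_x)\cup\lambda(P_y)$. Apply Lemma~\ref{choice} with $Y_u=\lambda(Q_u)$ and with $R'$ the set of unused edges of $R$, avoiding all labels that have already been chosen $\sqrt\beta n$ times. We check its hypotheses below.

Add a disjoint unit, label its vertices $u_1,u_2,\dots$, and subdivide its base with a vertex $z$ labelled $v$. Then add the following tubes.
\begin{enumerate}
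\item Join two of the facets at $z$ to $P_x$ and to $P_y$ respectively. This identifies $x$, $y$ and $z$.
\item For each $i$, join the first private facet of the new vertex labelled $u_i$ to $Q_{u_i}$. This identifies the new vertex with an old one.
\end{enumerate}

The sets $\lambda(P_x)-v$, $\lambda(P_y)-v$ and $\lambda(Q_{u_i})-u_i$ are pairwise disjoint, and contain no label of the unit. Hence the edges of the subdivided unit and the cross pairs of the tubes are all distinct, whichever enumerations we use. Each of them joins some $u_j$ to an element of $Z_j$, and so lies in $R'$. Likewise, each $r$-set that is required to be an edge of $\HH$ consists of some $u_j$ and a subset of $Z_j$. So Lemma~\ref{join} applies to every tube, and we may choose enumerations that respect the orientation.

To restore the marking, assign a third facet at $z$ to the merged vertex. Let the new home facet of $u_i$ be the second private facet of the vertex of the unit labelled $u_i$; all its labels lie in $U$. The step has destroyed only marked facets and facets of the new unit.

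It remains to verify that Lemma~\ref{choice} applies. There are at most $\beta n^2$ steps, so at most $s\sqrt\beta n$ labels are ever avoided. A given label $w$ plays the role of $v$ at most $\beta n$ times, so it appears on at most $3\sqrt\beta n$ of the subdivided units. Each step marks at most $s$ facets, all in its unit. So over the whole process, $w$ appears on at most $4s\sqrt\beta n$ marked facets. A step uses an edge at $w$ only if $w$ appears on its unit or on a marked facet that it destroys, and then it uses at most $s^2$ such edges. Thus at most $7s^3\sqrt\beta n$ edges at $w$ are used in total. All these quantities are less than $\theta|U|$ and $\beta'n$, as required.
\end{proof}

\subsection{Covering most of the edges}
The last ingredient is an approximate decomposition whose leftover has small maximum degree.

\begin{lemma}\label{pack}
Let $1/n\ll\e\ll\gamma,1/K$, let $F$ be given by Lemma~\ref{dense}, and let $G'\subset G$ satisfy $\delta(G')\ge(1-1/(1000r))n$. Then there are injectively labelled copies of $F$ whose graphs are edge-disjoint subgraphs of $G'$, and which cover all of $G'$ except for a graph of maximum degree at most $\gamma n$.
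\end{lemma}
\begin{proof}
Choose $m$ with $\e\ll1/m\ll\gamma,1/v(F)$. Add fewer than $m^2$ dummy vertices to $V$ so that Theorem~\ref{wilson} decomposes the complete graph on the enlarged set into copies of $K_m$, which we call \emph{blocks}. Apply a uniformly random permutation to this decomposition. A block is \emph{good} if it has no dummy vertex, all its $r$-subsets are edges of $\HH$, and it induces a subgraph of $G'$ of minimum degree at least $(1-1/(500r))m$.

Fix $v\in V$ and condition on the point sent to $v$. Each block through $v$ consists of $v$ and a uniformly random set of $m-1$ other vertices. It fails to be good with probability at most $o(1)+2\e m^r+me^{-\Omega(m)}\le\gamma/4$. These blocks are disjoint apart from $v$, so a transposition affects at most two of them. By Proposition~\ref{azuma} and a union bound, we may assume that for every $v\in V$, at most a $\gamma/2$ proportion of the blocks through $v$ fail to be good.

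The $1$-skeleton of $F$ has chromatic number between $4$ and $2r$, and its degrees have greatest common divisor $1$. In each good block, delete fewer than $e(F)$ edges of $G'$ so that the number remaining is divisible by $e(F)$. The minimum degree is still at least $(1-1/(400r))m$, so Theorem~\ref{decomp} decomposes the remaining edges into copies of the $1$-skeleton of $F$. All facets of these copies are edges of $\HH$. The number of uncovered edges at any vertex is at most
\[\left(\frac\gamma2+\frac{e(F)}{m-1}\right)(n+m^2)\le\gamma n.\qedhere\]
\end{proof}

\subsection{Prescribing the skeleton}
We can now assemble the manifold.

\begin{proof}[Proof of Theorem~\ref{skeleton}]
Choose a prime $q$ and further constants with
\[1/n\ll\e\ll1/K\ll\gamma_0\ll\gamma_1\ll1/q\ll\beta_1\ll\beta_2\ll\beta_3\ll\theta.\]
Partition $V$ as evenly as possible into classes $U_a$ indexed by the one-dimensional subspaces $a$ of $\F_q^{2r+1}$. The number $k$ of classes depends only on $q$ and $r$.

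\smallskip
\noindent\textbf{Prepare facets for later use.}
With these classes, $G$ is a reservoir in which every label sees every class. Using Lemma~\ref{place}, place one copy of $N$ and, for each label $v$, three units that lie in the class of $v$ and have $v$ as a root in their base. We may ensure that each label lies in at most $\gamma_1n/s$ of these pieces. Their disjoint union is a labelled manifold $M_1$ derived from $N$, and $\Delta(\Gamma(M_1))\le\gamma_1n$. Denote the bases of the three units rooted at $v$ by $Q_v^1$, $Q_v^2$ and $Q_v^3$.

\smallskip
\noindent\textbf{Set aside a sparse reservoir.}
Let $X$ consist of the edges of $G\setminus\Gamma(M_1)$ that lie inside a class, or join classes $U_a$ and $U_b$ with $a$ orthogonal to $b$. Then $\Delta(X)\le3n/q$. Any $2r$ subspaces are orthogonal to a common one, so $X$ is a reservoir with $k$ classes. Since $\gamma_1\ll1/k$, it remains one after the removal of any graph of maximum degree at most $\gamma_1n$.

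\smallskip
\noindent\textbf{Build absorbers.}
In this step and the next, we use a reservoir with one class, namely the graph of all edges of $G$ not yet used or set aside. Its complement will always have maximum degree at most $2\beta_3n<\theta n$.

Enumerate the edges of $X$ as $x_1,\dots,x_m$. Using Lemma~\ref{place}, set aside disjoint sets $C_1,\dots,C_{m-1}$ of $h-1$ edges each, whose union $C$ satisfies $\Delta(C)\le\beta_1n$. Put $C_0=C_m=\varnothing$ and
\[W_i=C_{i-1}\cup\{x_i\}\cup C_i\qquad\text{for }1\le i\le m.\]
Let $\mathcal T$ be the family of sets of $h$ edges that are contained in some $W_i$.

\begin{claim}\label{carry}
If $L\subset X$ and $h$ divides $|L|+|C|$, then $L\cup C$ can be partitioned into members of $\mathcal T$.
\end{claim}
\begin{poc}
For $i=1,\dots,m$ in turn, collect the unused edges of $C_{i-1}$, together with $x_i$ if it lies in $L$. Add at most $h-1$ edges of $C_i$ to make their number divisible by $h$, and split them into sets of size $h$. When $i=m$ no edges need to be added, by the divisibility assumption.
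\end{poc}

Each label is incident to $O(\beta_1n)$ members of $\mathcal T$. By Lemma~\ref{place}, we can place the absorber for every $T\in\mathcal T$, with roots $V(T)$, so that each label lies in at most $\beta_2n/s$ of them. Set aside the edges of the graph $A_T$ of each absorber, and add all the units of the absorbers to $M_1$ as disjoint components. This gives a labelled manifold $M_2$ derived from $N$. By Lemma~\ref{absorber}\ref{a1}, every $r$-subset of the labels of a member of $\FF_0\cup\FF_1$, in any absorber, is an edge of $\HH$.

\smallskip
\noindent\textbf{Merge for the first time.}
Mark $M_2$ as follows. For a vertex $x$ of a unit, let $P_x$ be a private facet. For the vertices of $N$, choose distinct facets by Hall's theorem, which applies because every vertex lies in at least $r$ facets. Take the $Q_v^1$ as home facets. Each label appears on at most $2\beta_2n$ marked facets.

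Lemma~\ref{merge} now gives a bijectively labelled manifold $M_3$ derived from $N$, using new edges that form a graph of maximum degree at most $\beta_3n$. The facets $Q_v^2$ and $Q_v^3$ survive, as do the bases of all units in the absorbers.

\smallskip
\noindent\textbf{Cover everything outside the reservoir and the absorbers.}
Let $G'$ be obtained from $G$ by removing $\Gamma(M_3)$, $X$, $C$ and all the $A_T$. Then $\delta(G')\ge(1-\theta)n$. By Lemma~\ref{pack}, we can cover $G'$ with edge-disjoint labelled copies of $F$, apart from a graph of maximum degree at most $\gamma_0n$. Since $F$ has minimum degree at least $K$, each label lies in at most $n/K$ of these copies.

For each uncovered edge $uv$ of $G'$, take a unit with $u$ and $v$ as roots in its base. By Lemma~\ref{place}, we can place all these units in $X$ so that each label lies in at most $\gamma_1n/s$ of them. Add the copies of $F$ and these units to $M_3$ as disjoint components. The result is a labelled manifold $M_4$ derived from $N$, with $G'\subset\Gamma(M_4)$.

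\smallskip
\noindent\textbf{Merge for the second time.}
Mark $M_4$ with respect to the classes $U_a$. Assign $Q_v^3$ to the vertex of $M_3$ labelled $v$. Use the facets from Lemma~\ref{dense} in the copies of $F$, and private facets in the new units. Take the $Q_v^2$ as home facets. Each label appears on at most
\[\gamma_1n+2rn/K+\gamma_1n\le3\gamma_1n\]
marked facets. Apply Lemma~\ref{merge} with the reservoir $X\setminus\Gamma(M_4)$. We obtain a bijectively labelled manifold $M_5$ derived from $N$, in which the bases of all units in the absorbers still survive.

\smallskip
\noindent\textbf{Absorb the remaining edges.}
The graph $G\setminus\Gamma(M_5)$ is the edge-disjoint union of $C$, the graphs $A_T$, and a set $L\subset X$. By Proposition~\ref{walkup} and the hypothesis on $e(G)$,
\[e(M_5)\equiv rn+\exc(N)\equiv e(G)\pmod h.\]
Each $A_T$ decomposes into copies of $J$, so $h$ divides $|L|+|C|$. By Claim~\ref{carry}, some subfamily $\mathcal T'\subset\mathcal T$ partitions $L\cup C$. Use $\FF_1$ in the absorber for each $T\in\mathcal T'$, and $\FF_0$ in every other absorber. This decomposes $G\setminus\Gamma(M_5)$ into copies of $J$.

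The sides of these copies are the label sets of distinct facets of $M_5$, and we oriented these facets so that each corresponding handle respects the orientation. Add all these handles, one at a time, using Lemma~\ref{join}. The resulting manifold $M$ is derived from $N$, is bijectively labelled, and has $\Gamma(M)=G$. It is connected because $G$ is, and so
\[\exc(M)=e(G)-rn+h=\exc(N)+hg.\]
By Proposition~\ref{walkup}, $M$ is a spanning copy of $N_g$ in $\HH$, and its vertex links are stacked if those of $N$ are.
\end{proof}

\subsection{Deducing the main result}\label{s:deduce}
When $g$ is well below its maximum, we shall find $N_g$ on a subset of the vertices and then extend it as follows.

\begin{lemma}\label{stack}
Let $1/n\ll\e\ll\eta$. Any copy of a manifold in $\HH$ that misses at least $\eta n$ vertices can be turned into a spanning copy by subdividing facets.
\end{lemma}
\begin{proof}
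Let $Z$ be the set of missed vertices, let $t=\lceil|Z|/2\rceil$, and let $\{z_{1-r},\dots,z_0\}$ be a facet. For $i=1,\dots,t$, choose $z_i$ uniformly among the unused vertices of $Z$ that form an edge with every $(r-1)$-subset of $\{z_{i-r},\dots,z_{i-1}\}$, and subdivide this facet with $z_i$. There are always at least $\eta n/3$ choices. Step $i$ leaves behind $r-1\ge3$ facets inside $\{z_{i-r},\dots,z_i\}$ that are not touched by later steps.

For $v\in Z$, call $i$ \emph{bad for $v$} if $v\notin\{z_1,\dots,z_i\}$ and there are $r-2$ of the vertices $z_{i-r},\dots,z_{i-1}$ that do not form an edge with $v$ and $z_i$. Given the earlier choices, this has probability at most $3r^2\e/\eta$. So we may assume that no $v$ has more than $t/(4r)$ bad indices.

Let $v\in Z$ be unused after $t$ steps. There are at least $t/2$ indices $i>r$ such that none of $i-r,\dots,i$ is bad for $v$. For such an $i$, the vertex $v$ forms an edge with every $(r-1)$-subset of $\{z_{i-r},\dots,z_i\}$. Hence at least $t$ facets can be subdivided with $v$. At most $t$ vertices are unused, so we can greedily assign them distinct facets.
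\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\kappa$ be the minimum of $\exc(M)-hg$ over all $g\ge0$ and all manifolds $M$ that are PL homeomorphic to $\NN_g$. This is a non-negative integer by Theorem~\ref{lbt}. The inequality in the statement is then necessary, by~\eqref{upper}.

For $\NN=\Sp^d$, the boundary of a simplex shows that $\kappa=0$. For $\NN=\Sp^{d-1}\tw\Sp^1$, Theorem~\ref{lbt} gives $\kappa\ge h$. Equality is attained by gluing two distant facets of a long stacked sphere without respecting the orientation.

For sufficiency, let $N\cong\NN_{g_0}$ attain the minimum, and let $\e_0$ be given by Theorem~\ref{skeleton} for $N$. Choose $n_1$ and $\e$ with $1/n\ll\e\ll1/n_1\ll\e_0,1/v(N)$. Suppose that $g$ satisfies the inequality, and let $n'\le n$ be the least integer with $n'\ge r$ and $hg+\kappa\le\binom{n'-r}{2}$.

If $n'\ge n_1$, then $g\ge g_0$. In this case, for $n'\le m\le n$, a graph on $m$ vertices has the number of edges that Theorem~\ref{skeleton} requires for $N_{g-g_0}\cong\NN_g$ exactly when its complement has
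\[D(m)=\binom{m-r}{2}-hg-\kappa\]
edges. The minimality of $n'$ gives $0\le D(m)\le(m-n'+1)m$. We distinguish three cases.

Suppose first that $n'\ge(1-\e_0/4)n$. Then $D(n)\le\e_0n^2/4+n$, so there is a graph on $V$ with $D(n)$ edges and maximum degree at most $\e_0n/2+4$. Apply Theorem~\ref{skeleton} to its complement.

Suppose next that $n_1\le n'<(1-\e_0/4)n$. A uniformly random set $V'$ of $n'$ vertices satisfies $\delta_d(\HH[V'])\ge(1-\e_0)n'$ with probability at least $1-(n')^de^{-\Omega(\e_0n')}>0$. Since $D(n')\le n'$, we may apply Theorem~\ref{skeleton} to $\HH[V']$ and the complete graph on $V'$ with $D(n')$ edges of a Hamiltonian cycle removed. Lemma~\ref{stack} then makes the resulting copy of $\NN_g$ spanning.

Finally, if $n'<n_1$, then $\NN_g$ has a combinatorial triangulation whose order is bounded in terms of $n_1$ and $\NN$. As $\e\ll1/n_1$, a random set of that many vertices induces a complete subhypergraph of $\HH$ with positive probability. So $\HH$ contains this triangulation, and we again finish with Lemma~\ref{stack}.
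\end{proof}

\begin{proof}[Proof of Corollary~\ref{formula}]
The displayed number is the least $n>d$ satisfying~\eqref{heawood}. No triangulation has fewer vertices, by Theorem~\ref{lbt} and~\eqref{upper}. For the converse, apply Theorem~\ref{main} to the complete hypergraph. Use $\NN=\Sp^d$ in the orientable case. In the non-orientable case, use $\NN=\Sp^{d-1}\tw\Sp^1$ with $g-1$ in place of $g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tight}]
By assumption, $g=\binom{n-r}{2}/h$ is an integer. Apply Theorem~\ref{skeleton} with $\HH$ and $G$ complete. For $N$, take either the boundary of a simplex or the non-orientable manifold of excess $h$ described in the proof of Theorem~\ref{main}; both have stacked vertex links. We obtain orientable and non-orientable $d$-spheres with $g$ handles that have complete $1$-skeleton and stacked vertex links. Their first Betti number is $g$ over every field, and $g=(n-4)(n-5)/20$ when $d=3$. Theorem~\ref{criterion} now applies.
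\end{proof}

\section{Conclusion}\label{s:conc}
Theorem~\ref{main} is exact in the number of handles, but not in the codegree. Unlike the constant $1/3$ in~\cite{GHMN}, our constant $1-\e$ is surely far from the truth.

\begin{problem}
For $d\ge3$, what is the least codegree density that forces a spanning copy of the $d$-sphere with $g$ handles for every $g$ satisfying~\eqref{heawood}?
\end{problem}

Our argument also needs $g$ to be very large. For surfaces, all exceptions to Heawood's formula for triangulations are known~\cite{JR,Ringel}. Corollary~\ref{formula} shows that each higher dimension has only finitely many exceptions, and it would be good to list them, at least for $d=3$.

The constant $\kappa$ in Theorem~\ref{main} is a PL invariant of $\NN$. It determines the least number of vertices in a combinatorial triangulation of $\NN_g$ for all large $g$. From its definition, it is at most the least excess of a combinatorial triangulation of $\NN$, but we do not know whether adding handles can ever help.

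\begin{problem}
Is $\kappa$ always equal to the least excess of a combinatorial triangulation of $\NN$?
\end{problem}

Finally, there is another natural extension of the map colour theorem, also going back to K\"uhnel~\cite{Kuhnel95}. It asks for triangulated $2k$-manifolds, other than the boundary of a simplex, in which every $k+1$ vertices span a face. Our method does not reach this question. A tube that merges two copies of a vertex creates only new edges, whereas a tube that merges two copies of an edge creates further copies of edges, which must be merged in turn. We do not know the answer even to the following much weaker question.

\begin{problem}
Are there triangulated closed $4$-manifolds with $n$ vertices and $\Omega(n^3)$ facets for arbitrarily large $n$?
\end{problem}

\begin{thebibliography}{99}
\bibitem{ALLR} J. Allsop, A. Lamaison, R. Lang and S. Rathke, \emph{Spanning components and surfaces under minimum vertex degree}, arXiv:2512.24242.
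\bibitem{BD08} B. Bagchi and B. Datta, \emph{Minimal triangulations of sphere bundles over the circle}, J. Combin. Theory Ser. A \textbf{115} (2008), 737--752.
\bibitem{BD11} B. Bagchi and B. Datta, \emph{On Walkup's class $\mathcal K(d)$ and a minimal triangulation of $(S^3\tw S^1)^{\#3}$}, Discrete Math. \textbf{311} (2011), 989--995.
\bibitem{BD14} B. Bagchi and B. Datta, \emph{On stellated spheres and a tightness criterion for combinatorial manifolds}, European J. Combin. \textbf{36} (2014), 294--313.
\bibitem{BDS} B. Bagchi, B. Datta and J. Spreer, \emph{A characterization of tightly triangulated $3$-manifolds}, European J. Combin. \textbf{61} (2017), 133--137.
\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo and D. Osthus, \emph{Edge-decompositions of graphs with high minimum degree}, Adv. Math. \textbf{288} (2016), 337--385.
\bibitem{BDSS} B. A. Burton, B. Datta, N. Singh and J. Spreer, \emph{A construction principle for tight and minimal triangulations of manifolds}, Exp. Math. \textbf{27} (2018), 22--36.
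\bibitem{CSS} J. Chestnut, J. Sapir and E. Swartz, \emph{Enumerative properties of triangulations of spherical bundles over $S^1$}, European J. Combin. \textbf{29} (2008), 662--671.
\bibitem{DS} B. Datta and N. Singh, \emph{An infinite family of tight triangulations of manifolds}, J. Combin. Theory Ser. A \textbf{120} (2013), 2148--2163.
\bibitem{DP} M. Delcourt and L. Postle, \emph{Refined absorption: a new proof of the existence conjecture}, arXiv:2402.17855.
\bibitem{DHLNZ} F. Di Braccio, B. Hearn, J. Lada, M. Neve and L.-M. Zhang, \emph{Spanning tight components in $4$-uniform hypergraphs}, arXiv:2602.23325.
\bibitem{Eff} F. Effenberger, \emph{Stacked polytopes and tight triangulations of manifolds}, J. Combin. Theory Ser. A \textbf{118} (2011), 1843--1862.
\bibitem{GHMN} A. Georgakopoulos, J. Haslegrave, R. Montgomery and B. Narayanan, \emph{Spanning surfaces in $3$-graphs}, J. Eur. Math. Soc. \textbf{24} (2022), 303--339.
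\bibitem{GKLMO} S. Glock, D. K\"uhn, A. Lo, R. Montgomery and D. Osthus, \emph{On the decomposition threshold of a given graph}, J. Combin. Theory Ser. B \textbf{139} (2019), 47--127.
\bibitem{ILMPS} F. Illingworth, R. Lang, A. M\"uyesser, O. Parczyk and A. Sgueglia, \emph{Spanning spheres in Dirac hypergraphs}, arXiv:2407.06275.
\bibitem{JR} M. Jungerman and G. Ringel, \emph{Minimal triangulations on orientable surfaces}, Acta Math. \textbf{145} (1980), 121--154.
\bibitem{Kalai} G. Kalai, \emph{Rigidity and the lower bound theorem I}, Invent. Math. \textbf{88} (1987), 125--151.
\bibitem{Kuhnel86} W. K\"uhnel, \emph{Higher-dimensional analogues of Cs\'asz\'ar's torus}, Results Math. \textbf{9} (1986), 95--106.
\bibitem{Kuhnel95} W. K\"uhnel, \emph{Tight polyhedral submanifolds and tight triangulations}, Lecture Notes in Mathematics 1612, Springer, 1995.
\bibitem{KL} W. K\"uhnel and F. H. Lutz, \emph{A census of tight triangulations}, Period. Math. Hungar. \textbf{39} (1999), 161--183.
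\bibitem{LSS} F. H. Lutz, T. Sulanke and E. Swartz, \emph{$f$-vectors of $3$-manifolds}, Electron. J. Combin. \textbf{16}(2) (2009), R13.
\bibitem{McD} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, Cambridge University Press, 148--188.
\bibitem{Mont} R. Montgomery, \emph{Fractional clique decompositions of dense graphs}, Random Structures Algorithms \textbf{54} (2019), 779--796.
\bibitem{NS} I. Novik and E. Swartz, \emph{Socles of Buchsbaum modules, complexes and posets}, Adv. Math. \textbf{222} (2009), 2059--2084.
\bibitem{Ringel} G. Ringel, \emph{Wie man die geschlossenen nichtorientierbaren Fl\"achen in m\"oglichst wenig Dreiecke zerlegen kann}, Math. Ann. \textbf{130} (1955), 317--326.
\bibitem{RY} G. Ringel and J. W. T. Youngs, \emph{Solution of the Heawood map-coloring problem}, Proc. Nat. Acad. Sci. U.S.A. \textbf{60} (1968), 438--445.
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, \emph{A Dirac-type theorem for $3$-uniform hypergraphs}, Combin. Probab. Comput. \textbf{15} (2006), 229--251.
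\bibitem{RT} V. R\"odl and R. Thomas, \emph{On the genus of a random graph}, Random Structures Algorithms \textbf{6} (1995), 1--12.
\bibitem{Walkup} D. W. Walkup, \emph{The lower bound conjecture for $3$- and $4$-manifolds}, Acta Math. \textbf{125} (1970), 75--107.
\bibitem{Wilson} R. M. Wilson, \emph{An existence theory for pairwise balanced designs III}, J. Combin. Theory Ser. A \textbf{18} (1975), 71--79.
\end{thebibliography}

\end{document}
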